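# KPZ growth of entanglement in random quantum circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nahum, Ruhman, Vijay and Haah conjectured that entanglement in one-dimensional random quantum circuits grows according to the KPZ equation. We prove that the second Rényi entropy of the Haar brickwork circuit converges to the KPZ equation as the local dimension $d$ tends to infinity. For every fixed $d\ge2$, we prove that the mean entropy grows strictly faster than the average purity predicts, and that the gap is $(384d^8)^{-1}+O(d^{-9})$. For random CNOT circuits on qubits, started from a domain wall, we prove Tracy–Widom fluctuations of the von Neumann entropy.

## 1. Introduction

### The model

Place a copy of $\mathbb C^d$ at each site of $\mathbb Z+\frac12$, and call the integers *cuts*. Let $\Lambda_t=\{x\in\mathbb Z:x+t\text{ even}\}$. In layer $t\ge1$, for each $x\in\Lambda_t$, an independent Haar unitary $U_{x,t}\in U(d^2)$ acts on the sites $x\pm\frac12$.

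The initial state is pure, and is a product state outside a finite interval. Each observable below involves finitely many gates and can be computed on a long finite chain.

Let $\rho_{x,t}$ be the reduced state to the left of $x$ after $t$ layers. The purity and the second Rényi entropy are
$$Z(x,t)=\operatorname{Tr}\rho_{x,t}^2,\qquad S(x,t)=-\log Z(x,t).$$
Set
$$K=\frac d{d^2+1},\qquad v_P=-\log(2K),\qquad W(x,t)=e^{v_Pt-S(x,t)}\quad(x\in\Lambda_t).$$

### Previous results

- Nahum, Ruhman, Vijay and Haah [NRVH] made the KPZ conjecture and tested it numerically. They also reduced one model to classical surface growth. There $d\to\infty$ at fixed time, and the noise comes from placing the gates at random.
- For a product initial state, $\mathbb EZ(x,t)=e^{-v_Pt}$ on $\Lambda_t$ [NVH, KRPS]. The authors of [KRPS] saw no KPZ fluctuations in the brickwork circuit, and suggested that a random geometry is needed.
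- Zhou and Nahum [ZN] used the non-rigorous replica trick to predict KPZ behaviour for the brickwork circuit. They found a crossover time of order $d^8$ and a correction $1/(384d^8)$ to the growth rate. This picture is used in recent work on classical simulation [LQVZ].

To my knowledge these predictions had not been proved, and even the strict positivity of the correction was not known for any $d$.

### New results

Let $L=4d^4$. Extend $W$ to real arguments by linear interpolation on a fixed periodic triangulation.

**Theorem 1 (the KPZ equation).** Suppose that $W(LX,0)$ converges locally uniformly, as $d\to\infty$, to a continuous function $z_0(X)>0$. For product states, $z_0=1$. Then $W(LX,L^2T)$ converges in law, locally uniformly, to the Itô solution of
$$\partial_T\mathcal Z=\tfrac12\partial_X^2\mathcal Z+\mathcal Z\dot B,\qquad \mathcal Z(\cdot,0)=z_0,$$
where $\dot B$ is space-time white noise.

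Since $\mathcal Z>0$ [M], the rescaled field $v_Pt-S$ converges to $\log\mathcal Z$, the Cole–Hopf solution of the KPZ equation.

For $z_0=1$, the variable $2T^{-1/3}(\log\mathcal Z(0,T)+T/24)$ converges to the GOE Tracy–Widom law ([Wu], with [J]). Thus $S$ has Tracy–Widom fluctuations with exponent $1/3$ when $d\to\infty$ and then $T\to\infty$.

**Theorem 2 (fixed dimension, infinite time).** Start from a product state. Let $\underline v$ and $\overline v$ be the lower and upper limits of $\mathbb ES(0,t)/t$ as $t\to\infty$.

(a) For every $d\ge2$, $\underline v>v_P$.

(b) Both $\underline v$ and $\overline v$ equal $v_P+\dfrac1{384\,d^8}+O(d^{-9})$.

The last result concerns a different gate set. Let $d=p$ be prime, and let each gate be $|y\rangle\mapsto|gy\rangle$ for $y\in\mathbb F_p^2$, with $g$ uniform in $GL_2(\mathbb F_p)$. For $p=2$ this is a uniform element of the group generated by the two CNOT gates. Start with $p^{-1/2}\sum_y|y\rangle$ at each negative site and $|0\rangle$ at each positive site.

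**Theorem 3 (Tracy–Widom law at fixed dimension).** In this circuit all Rényi entropies equal the von Neumann entropy, and
$$\frac{\frac{\sqrt p-1}{\sqrt p+1}\,n-S(0,2n)/\log p}{\sigma_p\,n^{1/3}},\qquad\text{with }\ \sigma_p=\frac{p^{1/6}(\sqrt p-1)^{1/3}}{\sqrt p+1},$$
converges in law to the GUE Tracy–Widom distribution as $n\to\infty$.

For Haar gates we treat only Rényi index two. We do not prove Tracy–Widom fluctuations at fixed $d$ for them, nor that $\underline v=\overline v$.

### Method

We use the idea behind the four point relation of Borodin and Gorin [BG]. An exponential of the height function solves a *linear* difference equation, up to a martingale noise with computable conditional variance. One solves the equation with its Green's function and then identifies the noise. The parabolic form of this idea goes back to Gärtner and to Bertini and Giacomin [BeGi].

Here the height is $S$ and its exponential is the purity, whose mean recursion appears in [NRVH]. The obstacle is that the conditional variance is not a function of the purities. It involves four copies of the state, and these observables generate an infinite hierarchy.

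We describe the hierarchy by the permutation spins of [ZN], where the leading permutations were also identified. We close it by a reflection positivity inequality. Positivity also lets us divide by a random normalisation, which gives estimates valid for all times.

Unless stated otherwise, $d$ is large and constants do not depend on $d$.

## 2. The linear equation and its noise

### 2.1 The equation

This subsection holds for all $d\ge2$. Let $\mathcal F_s$ be generated by the first $s$ layers. Write $W_s=W(\cdot,s)$ and $Pf(x)=\frac12(f(x-1)+f(x+1))$.

The purity is the expectation, in two copies of the state, of the swap of all sites left of the cut. Let $F$ be the swap at one site. The Haar average of $F\otimes1$ over a gate is its orthogonal projection onto the span of $1\otimes1$ and $F\otimes F$. This projection is $K(1\otimes1+F\otimes F)$. Therefore
$$W_s=PW_{s-1}+\xi_s,\qquad \mathbb E[\xi(x,s)\mid\mathcal F_{s-1}]=0.\tag{1}$$
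Given $\mathcal F_{s-1}$, the variable $\xi(x,s)$ depends only on $U_{x,s}$. So these variables are conditionally independent. Put
$$D(x,s)=\mathbb E[\xi(x,s)^2\mid\mathcal F_{s-1}],\qquad \bar D(x,s)=\mathbb E[D(x,s)\mid\mathcal F_{s-2}].$$

A partial trace over $\mathbb C^N$ increases the Hilbert–Schmidt norm by at most a factor $\sqrt N$. Apply this on both sides of a cut. It shows that purities at neighbouring cuts differ by at most a factor $d$. Layer $s$ does not change the purities at $x\pm1$ for $x\in\Lambda_s$. Hence
$$\tfrac12PW_{s-1}\le W_s\le d^2PW_{s-1}.\tag{2}$$

### 2.2 Four copies

In the symmetric group $S_4$, let $\delta$ be the distance generated by transpositions. Set
$$a=(12)(34),\quad b=(13)(24),\quad b'=(14)(23),\quad H=\{\mathrm{id},(12),(34),a\}.$$

A *configuration* $\sigma$ assigns a permutation $\sigma_u\in S_4$ to each site $u$. It equals $a$ far to the left and $\mathrm{id}$ far to the right. Its *walls* are the cuts where it changes. At time $s$ we only use configurations whose walls lie in $\Lambda_s$.

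Let $\Pi(\tau)$ permute the factors of $(\mathbb C^d)^{\otimes4}$. For the state $\psi_s$ at time $s$, define
$$I_s(\sigma)=\Big\langle\psi_s^{\otimes4},\ \bigotimes_u\Pi(\sigma_u)\,\psi_s^{\otimes4}\Big\rangle,\qquad Y_s(\sigma)=(2K)^{-2s}I_s(\sigma).$$
Always $|Y_0|\le1$, and $Y_0\equiv1$ for a product state.

The length $|\sigma|=\sum_u\delta(\sigma_u,\sigma_{u+1})$ is even and at least $2$. Call $\sigma$ *regular* if $|\sigma|=2$. This means that $(12)$ is present exactly to the left of some cut $x$, and $(34)$ exactly to the left of some cut $y$. Then $Y_s(\sigma)=W(x,s)W(y,s)$.

Let $\mathcal B$ be the set of irregular configurations whose value $I(\sigma)$ is nonnegative in every state.

**Lemma 4 (reflection).** For every $\sigma$ there are configurations $\sigma^1,\sigma^2$, whose walls are among those of $\sigma$, such that
$$|Y_s(\sigma)|^2\le Y_s(\sigma^1)Y_s(\sigma^2).$$
Each $\sigma^i$ either belongs to $\mathcal B$, or has a single wall $y$ and value $W(y,s)^2$. If $\sigma$ is irregular, at least one of them belongs to $\mathcal B$.

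*Proof.* The number $I_s(\sigma)$ is a contraction of four kets and four bras. Split them into two halves, copies $\{1,2\}$ and copies $\{3,4\}$. Perform the contractions inside each half. This gives tensors $\Theta_1,\Theta_2$ with $|I_s(\sigma)|\le\|\Theta_1\|\|\Theta_2\|$.

The square $\|\Theta_i\|^2$ is obtained by gluing half $i$ to its complex conjugate. At each site this again matches four kets with four bras. So $\|\Theta_i\|^2=I_s(\sigma^i)$, where $\sigma^i_u$ depends only on $\sigma_u$.

If $\sigma_u=(12)^k(34)^l$, then $\sigma_u^1=a^k$ and $\sigma^2_u=a^l$. If $\sigma_u\notin H$, a contraction at $u$ joins the two halves, and then $\sigma^1_u,\sigma_u^2\notin H$. Hence a regular $\sigma^i$ has a single wall, and $\sigma$ is regular whenever both $\sigma^i$ are. ∎

By Schur–Weyl duality, the Haar average of $\Pi(\alpha)\otimes\Pi(\alpha')$ over a gate is its orthogonal projection
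$$\sum_\tau J(\alpha,\alpha';\tau)\,\Pi(\tau)\otimes\Pi(\tau).$$
Since $\operatorname{Tr}\Pi(\pi)^*\Pi(\tau)=d^{4-\delta(\pi,\tau)}$, the coefficients solve
$$\sum_\tau G(\pi,\tau)J(\alpha,\alpha';\tau)=d^{-\delta(\pi,\alpha)-\delta(\pi,\alpha')},\qquad G(\pi,\tau)=d^{-2\delta(\pi,\tau)}.\tag{3}$$

Expand $G^{-1}$ in a Neumann series. Its $k$th term is a sum over at most $24^k$ paths, each of weight at most $d^{-2\max(k,\delta(\pi,\tau))}$. Thus $G^{-1}(\pi,\tau)=O(d^{-2\delta(\pi,\tau)})$, and its diagonal entries are $1+O(d^{-2})$. The triangle inequality now gives
$$|J(\alpha,\alpha';\tau)|\le Cd^{-\delta(\tau,\alpha)-\delta(\tau,\alpha')}\le Cd^{-\delta(\alpha,\alpha')}.\tag{4}$$

In layer $s$, only the gates at walls of $\sigma$ affect $Y_s(\sigma)$. Averaging over them gives
$$\mathbb E[Y_s(\sigma)\mid\mathcal F_{s-1}]=\sum_{\sigma'}\mathsf T(\sigma,\sigma')Y_{s-1}(\sigma'),\qquad \sum_{\sigma'}|\mathsf T(\sigma,\sigma')|\le d^2(C/d)^{|\sigma|}.\tag{5}$$
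Every wall of $\sigma'$ is adjacent to a wall of $\sigma$. For irregular $\sigma$, the bound in (5) is $O(d^{-2})$.

### 2.3 The variance

Set $\beta^2=1/(8d^4)=1/(2L)$.

**Lemma 5.** For $s\ge1$,
$$D(x,s)\le Cd^{-2}\,(PW_{s-1}(x))^2.\tag{6}$$
For $s\ge2$,
$$\big|\bar D(x,s)-\beta^2W(x,s-2)^2\big|\le C\beta^2\Big(\frac1d\sum_yW(y,s-2)^2+d\sum_\sigma Y_{s-2}(\sigma)\Big).\tag{7}$$
Here $y$ ranges over $\{x-2,x,x+2\}$, and $\sigma$ over the members of $\mathcal B$ with walls in that set.

*Proof.* Write $(a|\tau|\mathrm{id})$ for the configuration equal to $\tau$ at the sites $x\pm\frac12$, to $a$ on their left, and to $\mathrm{id}$ on their right. Subtracting the squared mean from the second moment gives
$$D(x,s)=(2K)^{-2}\sum_\tau j(\tau)Y_{s-1}(a|\tau|\mathrm{id}),\qquad j=J(a,\mathrm{id};\cdot)-K^2\mathbf 1_H.\tag{8}$$

*Step 1: the coefficients.* By (3),
$$(Gj)(\pi)=d^{-\delta(\pi,a)-\delta(\pi,\mathrm{id})}-K^2\sum_{\tau\in H}d^{-2\delta(\pi,\tau)}.$$
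Using $K^2(1+d^{-2})^2=d^{-2}$, we obtain the following values on all 24 permutations.

| $\pi$ | distances to the elements of $H$ | $\delta(\pi,a)+\delta(\pi,\mathrm{id})$ | $(Gj)(\pi)$ |
|---|---|---|---|
| $H$ | $0,1,1,2$ | $2$ | $0$ |
| $H(13)H$ (16 elements) | $1,2,2,3$ | $4$ | $0$ |
| $b,\ b'$ | $2,2,3,3$ | $4$ | $d^{-4}+O(d^{-6})$ |
| $(1324),\ (1423)$ | $2,2,3,3$ | $6$ | $O(d^{-6})$ |

Applying $G^{-1}$,
$$j=d^{-4}+O(d^{-6})\text{ on }\{b,b'\},\qquad j=O(d^{-8})\text{ on }H,\qquad j=O(d^{-6})\text{ elsewhere}.\tag{9}$$

*Step 2: proof of (6).* View $\psi_{s-1}$ as a family of matrices $A_i$. The index $i$ refers to the two middle sites, the rows to the sites on their left, and the columns to the sites on their right. Let
$$\Theta_{ijkl}=\operatorname{Tr}(A_iA_j^*A_kA_l^*).$$
By Cauchy–Schwarz,
$$\|\Theta\|\le\sum_{i,j}\|A_iA_j^*\|_{\rm HS}^2=\operatorname{Tr}\Big(\sum_iA_i^*A_i\Big)^2=Z(x+1,s-1).$$

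Each half of $I_{s-1}(a|\tau|\mathrm{id})$ arises from $\Theta$ by $k$ partial traces over $\mathbb C^{d^2}$. Here $k=0$ for $\tau\in\{b,b'\}$, $k=2$ for $\tau\in H$, and $k\le1$ otherwise. So
$$|Y_{s-1}(a|\tau|\mathrm{id})|\le d^{2k}W(x+1,s-1)^2.$$
Together with (8) and (9), this proves (6).

*Step 3: proof of (7).* Average (8) over the two gates at $x\pm1$ in layer $s-1$:
$$\bar D(x,s)=(2K)^{-4}\sum_{\tau_1,\tau_2}c(\tau_1,\tau_2)\,Y_{s-2}(a|\tau_1|\tau_2|\mathrm{id}),$$
$$c(\tau_1,\tau_2)=\sum_\tau j(\tau)J(a,\tau;\tau_1)J(\tau,\mathrm{id};\tau_2).$$
The three bars stand at $x-2$, $x$ and $x+2$.

By (4) and (9), each term with $\tau\notin\{b,b'\}$ is $O(d^{-10})$. The two terms with $\tau\in\{b,b'\}$ are $O(d^{-8})$. By (4), they too are $O(d^{-10})$ if $\tau_1\in H\setminus\{a\}$ or $\tau_2\in H\setminus\{\mathrm{id}\}$.

The function $J$ is invariant under simultaneous left or right multiplication of its arguments. So (9) shows that $J(a,\tau;a)$ and $J(\tau,\mathrm{id};\mathrm{id})$ both equal $K^2+O(d^{-8})$ for $\tau\in\{b,b'\}$. Hence
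$$c(a,\mathrm{id})=2d^{-4}K^4+O(d^{-10}).$$

It follows that $\bar D(x,s)-\beta^2W(x,s-2)^2$ is a combination of regular terms with coefficients $O(\beta^2d^{-2})$ and irregular terms with coefficients $O(\beta^2)$. Apply Lemma 4, and use $2\sqrt{AB}\le A/d+dB$. ∎

### 2.4 Higher moments

**Lemma 6.** Let $f$ be a polynomial in the entries of $m$ independent Haar unitaries of size $N\ge2$ and their conjugates. Suppose it has degree at most $8$ in each unitary, and is unchanged when any one of them is multiplied by a phase. Then $\|f\|_q\le C_q^m\|f\|_1$ for all finite $q\ge1$, with $C_q$ independent of $N$.

*Proof.* Let $m=1$ and $q>2$. We may work on $SU(N)$ with the Hilbert–Schmidt metric, whose Ricci curvature is $N/2$. The Bakry–Émery criterion [AGZ, §4.4 and Appendix F] and Gross's theorem [Gr] give $\|e^{t\Delta}g\|_q\le\|g\|_2$ for $t=C_q/N$.

Polynomials of degree at most $8$ form a $\Delta$-invariant space. The Casimir eigenvalue of the standard representation is less than $N$, so $-\Delta\le64N$ on this space. Taking $g=e^{-t\Delta}f$ gives $\|f\|_q\le C_q\|f\|_2$.

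Interpolation replaces $\|f\|_2$ by $\|f\|_1$. For general $m$, iterate using Minkowski's integral inequality. ∎

## 3. Proof of Theorem 1

**Moments.** Fix $q\ge2$ and $T_0<\infty$; constants may depend on both. Put
$$M_s=1\vee\max_{r\le s}\sup_x\|W(x,r)\|_{2q}^2,\qquad N_s=\sup_\sigma\|Y_s(\sigma)\|_q.$$

For $\sigma\in\mathcal B$, the variable $Y_s(\sigma)$ is nonnegative and involves at most $|\sigma|$ gates of layer $s$. Lemma 6, applied conditionally, and (5) give
$$\|Y_s(\sigma)\|_q\le C^{|\sigma|}\big\|\mathbb E[Y_s(\sigma)\mid\mathcal F_{s-1}]\big\|_q\le Cd^{-2}N_{s-1}.$$
Lemma 4 then yields $N_s\le\max(M_s,Cd^{-2}N_{s-1})$. Since $N_0\le1$, we get $N_s\le M_s$ for all $s$. Inserting these bounds in (7),
$$\|\bar D(x,s)-\beta^2W(x,s-2)^2\|_q\le C\beta^2M_{s-2}/d\qquad(s\ge3).\tag{10}$$
Two more applications of Lemma 6 give
$$\|\xi(x,s)\|_{2q}^2\le C\|D(x,s)\|_q\le C\|\bar D(x,s)\|_q\le CL^{-1}M_{s-2}\qquad(s\ge3).\tag{11}$$
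For $s=1,2$, Lemma 6 and (6) give $\|\xi(x,s)\|_{2q}\le C/d$.

Now solve (1):
$$W_t=P^tW_0+\sum_{1\le s\le 2\wedge t}P^{t-s}\xi_s+\Xi_t,\qquad \Xi_t=\sum_{s=3}^tP^{t-s}\xi_s.\tag{12}$$
Let $g_k$ be the kernel of $P^k$, with $g_k=0$ for $k<0$. We have $\sum_xg_k(x)^2\le C(k+1)^{-1/2}$. The Burkholder and Minkowski inequalities give
$$M_t\le C+\frac CL\sum_{s=3}^t(t-s+1)^{-1/2}M_{s-2}.$$
Multiply by $e^{-\lambda t/L^2}$. The resulting convolution kernel has mass at most $C\lambda^{-1/2}$, which is below $\frac12$ for a large constant $\lambda$. Hence $M_t\le C$ for $t\le T_0L^2$.

**Tightness.** Since $0\le W_0\le1$, the first term of (12) converges locally uniformly after rescaling. The second has $L^{2q}$ norm $O(1/d)$ at each of the $O(d^{12})$ lattice points of a rescaled compact set. Taking $q>6$, it tends to zero locally uniformly in probability.

For the third term, use the standard random walk estimate
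$$\sum_{s,y}\big(g_{t-s}(x-y)-g_{t'-s}(x'-y)\big)^2\le C\big(|x-x'|+|t-t'|^{1/2}\big),\qquad x\in\Lambda_t,\ x'\in\Lambda_{t'}.$$
With (11), it gives
$$\|\Xi_t(x)-\Xi_{t'}(x')\|_{2q}^2\le \frac CL\big(|x-x'|+|t-t'|^{1/2}\big).$$
Kolmogorov's criterion, with $q$ large, proves tightness.

**The limit.** We use the following characterisation [BeGi, Proposition 4.11]. Let $\mathcal Z$ be a continuous field with initial value $z_0$ and with second moments bounded on bounded time intervals. Suppose that for every $\phi\in C_c^\infty(\mathbb R)$,
$$\langle\mathcal Z_T,\phi\rangle-\langle z_0,\phi\rangle-\tfrac12\int_0^T\langle\mathcal Z_r,\phi''\rangle\,dr\tag{13}$$
is a martingale with bracket $\int_0^T\langle\mathcal Z_r^2,\phi^2\rangle\,dr$. Then $\mathcal Z$ has the law of the solution in Theorem 1.

By (1) and summation by parts, along any convergent subsequence (13) is the limit of the martingales
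$$\frac2L\sum_{s\le L^2T}\ \sum_{x\in\Lambda_s}\phi(x/L)\xi(x,s).$$
By conditional independence, their predictable brackets are
$$\frac4{L^2}\sum_{s\le L^2T}\ \sum_{x\in\Lambda_s}\phi(x/L)^2D(x,s).$$

The layers $s=1,2$ are negligible. Replacing $D$ by $\bar D$ changes the bracket by a sum of $O(L^2)$ martingale differences. By (11), each has $L^2$ norm $O(L^{-2})$, so the change tends to zero. By (10), replacing $\bar D$ by $\beta^2W(x,s-2)^2$ costs $O(1/d)$. What remains is
$$\frac2{L^3}\sum_{s,x}\phi(x/L)^2W(x,s-2)^2,$$
a Riemann sum for the required bracket. The moment bounds let both martingale properties pass to the limit. ∎

## 4. An estimate valid at all times

In Sections 4 and 5 the initial state is a product state. For nonnegative functions, write
$$\langle f,g\rangle=\sum_xf(x)g(x),\qquad R(f,g)=\frac{\sum_xf(x)^2g(x)^2}{\langle f,g\rangle^2}\le1.$$
Fix $s$ and a nonzero summable function $u\ge0$ on $\Lambda_s$. Define
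$$n_k=\langle W_{s-k},P^ku\rangle,\qquad \Delta_k=\frac{n_k}{n_{k+1}}-1,\qquad Q=\frac{\sum_xW(x,s-2)^2u(x)^2}{n_2^2}.$$
By (1) and (2), $\Delta_k$ lies in $[-\frac12,d^2]$. Given $\mathcal F_{s-k-1}$, it has mean zero and variance
$$\eta_k^2=n_{k+1}^{-2}\sum_xD(x,s-k)\,(P^ku(x))^2.$$
These facts hold for all $d\ge2$.

**Proposition 7.** For large $d$, uniformly in $s\ge3$ and $u$,
$$\Big|\mathbb E\log\frac{n_0}{n_1}+\frac{\beta^2}2\mathbb EQ\Big|\le\frac{C\beta^2}d\sum_{k=2}^s4^{-k}R_k,\qquad R_k=\mathbb ER(W_{s-k},P^ku).$$

*Proof.* By (6), $\eta_k\le C/d$ deterministically. Conditional independence and Lemma 6 give $\mathbb E[\Delta_0^4\mid\mathcal F_{s-1}]\le C\eta_0^4$. Since $\Delta_0\ge-\frac12$, Taylor's formula gives
$$\mathbb E\log(n_0/n_1)=-\tfrac12(1+O(1/d))\,\mathbb E\eta_0^2.$$

Next, $|n_2^2/n_1^2-1|\le C|\Delta_1|$. By Cauchy–Schwarz and Lemma 6,
$$\mathbb E\big[D(x,s)|\Delta_1|\bigm|\mathcal F_{s-2}\big]\le C\bar D(x,s)/d.$$
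Therefore
$$\mathbb E\log\frac{n_0}{n_1}=-\tfrac12(1+O(1/d))\sum_xu(x)^2\,\mathbb E\frac{\bar D(x,s)}{n_2^2}.\tag{14}$$

We now bound the error in (7). For $2\le k\le s$, let
$$m_k(x)=\max_{y}\mathbb E\frac{W(y,s-k)^2}{n_k^2},\qquad m_k'(x)=\max_\sigma\mathbb E\frac{Y_{s-k}(\sigma)}{n_k^2}.$$
Here $y$ ranges over $\Lambda_{s-k}\cap[x-k,x+k]$, and $\sigma$ over the members of $\mathcal B$ with walls in that set.

For such $\sigma$ we have $Y_{s-k}(\sigma)\ge0$. So we may bound $n_k^{-2}$ by $4n_{k+1}^{-2}$ and then condition on $\mathcal F_{s-k-1}$. By (5) and Lemma 4,
$$m_k'\le Cd^{-2}(m_{k+1}+m_{k+1}')\qquad(k<s).$$
Since $Y_0\equiv1$, we have $m_s'\le m_s$. Iterating,
$$m_2'\le2\sum_{k=3}^s(Cd^{-2})^{k-2}m_k.$$

Finally, $\sum_{x:|x-y|\le k}u(x)\le2^kP^ku(y)$. This gives
$$\sum_xu(x)^2m_k(x)\le4^kR_k,\qquad \mathbb EQ\le16R_2.$$
Insert (7) into (14). The total error is at most
$$C\beta^2\Big(\frac{R_2}d+d\sum_{k=3}^s(Cd^{-2})^{k-2}R_k\Big),$$
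which implies the claim. ∎

By conditioning, the proposition also applies to a random $u$ independent of the circuit.

## 5. Proof of Theorem 2

We compare the circuit with a directed polymer, exchanging one layer at a time as in Lindeberg's method. The polymer noise is chosen slightly weaker or slightly stronger than $\beta$. The mismatch then absorbs the errors in Proposition 7.

Since $S(0,2n+1)=S(0,2n)$, it suffices to consider even $t$.

### 5.1 Polymer facts

We use i.i.d. weights $\omega$, independent of the circuit, with mean $1$ and small variance $\gamma^2$. They are of one of two kinds:

- *two-point* weights, $\omega=1\pm\gamma$;
- *inverse-gamma* weights, $\omega=(\theta-1)/\Gamma_\theta$, where $\Gamma_\theta$ is a gamma variable of shape $\theta=2+\gamma^{-2}$.

In both cases $\|\omega-1\|_6\le C\gamma$ and $\mathbb E\omega^{-2}\le C$.

**(P1)** If $\mu\ge0$ and $\sum_y\mu_y\le1$, then
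$$\mathbb E\log\Big(1+\sum_y\mu_y(\omega_y-1)\Big)=-\tfrac12\gamma^2(1+O(\gamma))\sum_y\mu_y^2.$$

To see this, call the inner sum $z$. Then $\|z\|_6\le C\gamma\|\mu\|_2$ by Burkholder's inequality, and $\mathbb E(1+z)^{-2}\le C$ by convexity. Now use $|\log(1+z)-z+z^2/2|\le|z|^3(1+(1+z)^{-1})$.

**(P2)** Fix $f,V\ge0$ with $0<\langle f,P^kV\rangle<\infty$. Let $V'=\omega_kP\cdots\omega_1PV$, where each $\omega_i$ multiplies by an independent layer of weights. Then for every $y$,
$$\frac{(P^kV(y))^2}{\langle f,P^kV\rangle^2}\le e^{2k\gamma^2}\,\mathbb E\frac{V'(y)^2}{\langle f,V'\rangle^2}.$$

Indeed, assume $P^kV(y)>0$. The ratio $A=V'(y)/P^kV(y)$ is a convex combination of products of $k$ weights. So $\mathbb E\log A\ge k\,\mathbb E\log\omega\ge-k\gamma^2$. The ratio $B=\langle f,V'\rangle/\langle f,P^kV\rangle$ has mean one, so $\mathbb E\log B\le0$. Jensen's inequality gives $\mathbb E[A^2/B^2]\ge e^{-2k\gamma^2}$.

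**(P3)** This is Seppäläinen's stationarity [Se]. Call a positive random function $V$ on $\Lambda_s$ *stationary* if its ratios $V(y+1)/V(y-1)$ are distributed as $A_y/B_y$, where all $A_y,B_y$ are independent gamma variables of shape $\theta/2$. For inverse-gamma weights, $V'=\omega PV$ is again stationary, and
$$\mathbb E\log\frac{V'(y)}{V(y-1)}=\varphi(\gamma):=\log\frac{\theta-1}2-\Psi(\theta/2)=-\frac{\gamma^4}6+O(\gamma^6).$$
Here $\Psi$ is the digamma function.

Indeed, $A_y+B_y$ is independent of $A_y/B_y$, so we may take $\omega_y=(\theta-1)/(A_y+B_y)$. Then
$$V'(y)=\frac{\theta-1}{2}\frac{V(y-1)}{B_y}=\frac{\theta-1}2\frac{V(y+1)}{A_y}.$$
Thus $V'(y+2)/V'(y)=A_y/B_{y+2}$. The expansion of $\varphi$ follows from $\Psi(z+\frac12)=\log z+\frac1{24z^2}+O(z^{-4})$.

### 5.2 Comparison with the stationary polymer

In this subsection $d\ge2$ is arbitrary, $\gamma$ is small, and $0<\kappa\le\gamma$. Let $V$ be stationary on $\Lambda_s$, independent of the circuit, and equal to $1$ at the point of $\Lambda_s\cap\{0,1\}$. Take
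$$u(x)=e^{-\kappa|x|}V(x),\qquad \Phi_s=\mathbb E\log\langle W_s,u\rangle,\qquad r_s=\mathbb ER(W_s,u).$$
The function $\log V$ is a centred random walk with finite variance. So $u$ is almost surely summable and $\Phi_s$ is finite. For even $t$,
$$\mathbb E\log W(0,t)\le\Phi_t.\tag{15}$$

Moving $e^{-\kappa|x|}$ through $P$ costs a factor between $e^{-\kappa}$ and $e^\kappa$. Hence (P2) and (P3) give
$$R_k\le e^{k(4\kappa+2\gamma^2)}r_{s-k}\le2^kr_{s-k}.\tag{16}$$
Likewise, inserting one layer of weights and using (P1)–(P3) gives
$$\mathbb E\log n_1\le\Phi_{s-1}+\varphi(\gamma)+\kappa+\tfrac12\gamma^2(1+C\gamma)r_{s-1}.$$
Since $\Phi_s=\mathbb E\log n_0$, this says
$$\Phi_s-\Phi_{s-1}\le\varphi(\gamma)+\kappa+\tfrac12\gamma^2(1+C\gamma)r_{s-1}+\mathbb E\log\frac{n_0}{n_1}.\tag{17}$$

We also claim that
$$\mathbb EQ\ge(1-C\gamma)r_{s-2}.\tag{18}$$
Let $\mu$ be the probability vector proportional to $W_{s-2}u$, and let $\zeta=P^2V/V-1$. Then
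$$Q\ge e^{-4\kappa}\frac{\sum_x\mu_x^2}{(1+\sum_y\mu_y\zeta_y)^2}\ge e^{-4\kappa}\sum_x\mu_x^2\Big(1-2\sum_y\mu_y|\zeta_y|\Big).$$

Fix $y$. Let $\ell$ be the sum of the absolute values of the two increments of $\log V$ adjacent to $y$. Then $|\zeta_y|\le\ell e^\ell$, $\|\ell\|_2\le C\gamma$ and $\mathbb Ee^{8\ell}\le C$.

Setting these two increments to zero gives a vector $\mu^0$, independent of them, with $e^{-\ell}\mu^0\le\mu\le e^\ell\mu^0$. Therefore
$$\mathbb E[\mu_x^2\mu_y|\zeta_y|]\le\frac{\mathbb E[\ell e^{4\ell}]}{\mathbb E[e^{-3\ell}]}\,\mathbb E[\mu_x^2\mu_y]\le C\gamma\,\mathbb E[\mu_x^2\mu_y].$$
Summing over $x$ and $y$ proves (18).

### 5.3 The lower bound in (b)

Take $\gamma^2=\beta^2(1-C_0/d)$. By Proposition 7 and (16)–(18), for $s\ge3$,
$$\Phi_s-\Phi_{s-1}\le\varphi(\gamma)+\kappa+\frac{\gamma^2}2(1+C\gamma)r_{s-1}-\frac{\beta^2}2(1-C\gamma)r_{s-2}+\frac{C\beta^2}d\sum_{k=2}^s2^{-k}r_{s-k}.$$
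Sum over $3\le s\le t$. If $C_0$ is a large constant, each $r_j$ with $1\le j\le t-2$ has a nonpositive total coefficient. Since $0\le r_j\le1$,
$$\Phi_t\le\Phi_2+(\varphi(\gamma)+\kappa)(t-2)+C.$$
Use (15), let $t\to\infty$, and then let $\kappa\to0$. This gives
$$\underline v\ge v_P-\varphi(\gamma)=v_P+\frac1{384d^8}+O(d^{-9}).$$

### 5.4 The upper bound in (b)

Now take two-point weights with $\gamma^2=\beta^2(1+C_0/d)$. Define, backwards in time,
$$V_t=\mathbf 1_{\{0\}},\qquad V_{s-1}=\omega_{s-1}PV_s.$$
At time $s$ use $u=V_s$, and redefine
$$\Phi_s=\mathbb E\log\langle W_s,V_s\rangle,\qquad r_s=\mathbb ER(W_s,V_s).$$
Then $\Phi_t=\mathbb E\log W(0,t)$. By (P2), $R_k\le e^{2k\gamma^2}r_{s-k}$. By (P1) and $|\omega-1|=\gamma$,
$$\mathbb E\log n_1-\Phi_{s-1}=\tfrac12\gamma^2(1+O(\gamma))r_{s-1}.$$

The binomial formula gives $g_k\le\frac{k+2}{k+1}g_{k+2}$. For $s\le t-d$, the function $V_s$ lies between $(1-\gamma)^dP^dV_{s+d}$ and $(1+\gamma)^dP^dV_{s+d}$. As $\gamma d=O(1/d)$, these facts imply
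$$V_s\le(1+C/d)P^2V_s.$$
Hence $\mathbb EQ\le(1+C/d)r_{s-2}$. For $3\le s\le t-d$, Proposition 7 now yields
$$\Phi_s-\Phi_{s-1}\ge\frac{\gamma^2}2(1-C\gamma)r_{s-1}-\frac{\beta^2}2\Big(1+\frac Cd\Big)r_{s-2}-\frac{C\beta^2}d\sum_{k=2}^s2^{-k}r_{s-k}.$$

The other increments are bounded below by a constant, by (2). For large $C_0$, all but boundedly many $r_j$ have nonnegative total coefficients in the sum over $s$. Thus
$$\mathbb E\log W(0,t)\ge\Phi_0-Cd.$$

It remains to bound $\Phi_0=\mathbb E\log\sum_yV_0(y)$. The sum is affine in each weight, with nonnegative coefficients. Replace the weights, one at a time, by inverse-gamma weights of variance $\tilde\gamma^2=\gamma^2(1+C_1\gamma)$. By (P1), this cannot increase $\Phi_0$ if $C_1$ is large.

With the new weights, let $F_0$ be an independent stationary function with $F_0(0)=1$, and let $F_s=\omega_sPF_{s-1}$. By (P3), $\mathbb E\log F_t(0)=t\varphi(\tilde\gamma)$. Also
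$$F_t(0)=\omega_t(0)\sum_{|y|\le t}V_0(y)\frac{F_0(y)}{\omega_0(y)},\qquad \mathbb E\max_{|y|\le t}\log\frac{F_0(y)}{\omega_0(y)}=O(\sqrt t).$$
So $\Phi_0\ge t\varphi(\tilde\gamma)-O(\sqrt t)$, and
$$\overline v\le v_P-\varphi(\tilde\gamma)=v_P+\frac1{384d^8}+O(d^{-9}).$$
This completes (b).

### 5.5 Proof of (a)

Fix $d\ge2$ and return to the notation of §5.2. Constants may now depend on $d$, but not on $\gamma$, $\kappa$ or $t$.

Let $\varepsilon_s=\mathbb E\eta_0^2$ at time $s$. Since $\Delta_0\in[-\frac12,d^2]$,
$$\mathbb E\log(n_0/n_1)\le-c\,\varepsilon_s\tag{19}$$
for some $c>0$. By (P2) and (P3), $\mathbb E\eta_1^2\le2\varepsilon_{s-1}$.

We show that the noise cannot be small on average. As a function of $U_{x,s}$, the variable $\xi(x,s)$ lies in a fixed finite-dimensional space of continuous functions. Its supremum norm is therefore at most $CD(x,s)^{1/2}$.

If $U_{x,s}$ were the identity, the purity at $x$ would be the same as at time $s-2$. Then $W(x,s)$ would equal $\lambda W(x,s-2)$, where $\lambda=(2K)^{-2}>1$. Comparing the actual gate with the identity gives
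$$\lambda W(x,s-2)\le W(x,s)+CD(x,s)^{1/2}.$$
Multiply by $u(x)/n_2$ and take the $\ell^2$ norm in $x$. Since $R\le1$ and the $\Delta_k$ are bounded,
$$\lambda Q^{1/2}\le R(W_s,u)^{1/2}+C(|\Delta_0|+|\Delta_1|+\eta_0).$$
Take $L^2$ norms and use (18). For small $\gamma$ and $s\ge2$,
$$\tfrac{1+\lambda}2\,r_{s-2}^{1/2}\le r_s^{1/2}+C\big(\varepsilon_s^{1/2}+\varepsilon_{s-1}^{1/2}\big).$$
Now take the $\ell^2$ norm over $2\le s\le t$. Since $\frac{1+\lambda}2>1$ and $r_s\le1$,
$$\sum_{s=0}^tr_s\le C+C\sum_{s=1}^t\varepsilon_s.$$

Sum (17), using this bound and (19). If $\gamma$ is small enough that $C\gamma^2<c$, then
$$\Phi_t\le\Phi_0+(\varphi(\gamma)+\kappa)t+C.$$
Let $t\to\infty$ and then $\kappa\to0$. By (15), $\underline v\ge v_P-\varphi(\gamma)>v_P$. ∎

## 6. Proof of Theorem 3

We track the endpoints of vectors, as in the stabiliser picture of [NRVH]. Their exact dynamics reflects the known link between flags over finite fields, Hecke algebras and exclusion processes; see [Bu] for the latter two.

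Work on a long finite chain. The state is the uniform superposition over a subspace $E$ of $\mathbb F_p^{\text{sites}}$. Let $E_{<x}$ and $E_{>x}$ consist of its vectors supported to the left and to the right of $x$.

Splitting $E$ into cosets of $E_{<x}\oplus E_{>x}$ gives a Schmidt decomposition with equal coefficients. Hence all the entropies agree, and
$$S(x,t)/\log p=h(x,t)-k(x,t),\qquad h=\dim E-\dim E_{<x},\quad k=\dim E_{>x}.$$

**The term $h$.** Put a particle at each site across which $\dim E_{<x}$ increases. Then $h(x,t)$ counts the particles to the right of $x$.

Consider a gate $g$ at $x$. Let $\bar E\subset\mathbb F_p^2$ be the projection of $E_{<x+1}$ onto the gate's two sites. Its dimension is the number of particles on these sites. The gate preserves the dimensions of $E_{<x-1}$ and $E_{<x+1}$. After it acts,
$$\dim E_{<x}=\dim E_{<x-1}+\dim\big(g\bar E\cap(\mathbb F_p\times\{0\})\big).$$
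With zero or two particles, nothing moves. With one particle, $g\bar E$ is uniform among the $p+1$ lines. So the particle leaves on the left with probability $1/(p+1)$, independently of the past and of the other gates.

Initially the particles fill the negative sites. Index the gates that can move them by $(x,t)=(j-i,i+j)$ with $i,j\ge1$. The particle paths then form the stochastic six-vertex model in the quadrant, with step boundary data and
$$b_1=\frac p{p+1},\qquad b_2=\frac1{p+1}.$$
Up to a bounded difference of conventions, $h(0,2n)$ is its height function $\mathsf H(n,n)$.

Borodin, Corwin and Gorin [BCG, Theorem 1.2] proved the following for $0<b_2<b_1<1$. With $\varkappa=(1-b_1)/(1-b_2)$, the variable
$$\Big(\frac{1-\sqrt\varkappa}{1+\sqrt\varkappa}\,n-\mathsf H(n,n)\Big)\Big/\Big(\frac{\varkappa^{1/6}(1-\sqrt\varkappa)^{1/3}}{1+\sqrt\varkappa}\,n^{1/3}\Big)$$
converges to the GUE Tracy–Widom law. Here $\varkappa=1/p$, which gives the constants in Theorem 3.

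**The term $k$.** By the mirror argument, $k(x,t)$ counts the particles to the right of $x$ in a second system. In that system a lone particle leaves a gate on the right with probability $1/(p+1)$. Checking the cases of zero, one and two particles gives
$$\mathbb E\big[p^{k(x,t)}\mid\mathcal F_{t-1}\big]=\frac{p^{k(x-1,t-1)}+p\cdot p^{k(x+1,t-1)}}{p+1}.$$
This is the four point relation of [BG] in the case $b_1+b_2=1$.

The function $1+p^{-x}$ is a time-independent solution of this recursion. It dominates the initial value $p^{\max(-x,0)}$. Hence $\mathbb Ep^{k(0,2n)}\le2$ for all $n$. So $k(0,2n)/n^{1/3}\to0$ in probability, and the theorem follows. ∎

## References

- [AGZ] G. Anderson, A. Guionnet, O. Zeitouni, *An Introduction to Random Matrices*, Cambridge University Press, 2010.
- [BeGi] L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, *Comm. Math. Phys.* 183 (1997).
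- [BCG] A. Borodin, I. Corwin, V. Gorin, Stochastic six-vertex model, arXiv:1407.6729.
- [BG] A. Borodin, V. Gorin, A stochastic telegraph equation from the six-vertex model, arXiv:1803.09137.
- [Bu] A. Bufetov, Interacting particle systems and random walks on Hecke algebras, arXiv:2003.02730.
- [Gr] L. Gross, Logarithmic Sobolev inequalities, *Amer. J. Math.* 97 (1975).
- [J] K. Johansson, Discrete polynuclear growth and determinantal processes, *Comm. Math. Phys.* 242 (2003).
- [KRPS] C. von Keyserlingk, T. Rakovszky, F. Pollmann, S. Sondhi, Operator hydrodynamics, OTOCs, and entanglement growth in systems without conservation laws, arXiv:1705.08910.
- [LQVZ] Y. Liu, Y. Quek, S. Vardhan, T. Zhou, An efficient classical algorithm for OTOCs in chaotic quantum dynamics, arXiv:2611.12773.
- [M] C. Mueller, On the support of solutions to the heat equation with noise, *Stochastics Stochastics Rep.* 37 (1991).
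- [NRVH] A. Nahum, J. Ruhman, S. Vijay, J. Haah, Quantum entanglement growth under random unitary dynamics, arXiv:1608.06950.
- [NVH] A. Nahum, S. Vijay, J. Haah, Operator spreading in random unitary circuits, arXiv:1705.08975.
- [Se] T. Seppäläinen, Scaling for a one-dimensional directed polymer with boundary conditions, *Ann. Probab.* 40 (2012).
- [Wu] X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547. Convergence of the KPZ equation to the KPZ fixed point is due to Quastel–Sarkar and to Virág; this paper gives an independent proof.
- [ZN] T. Zhou, A. Nahum, Emergent statistical mechanics of entanglement in random unitary circuits, arXiv:1804.09737.
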